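\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{stheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\newtheorem*{note}{Note}

\newcommand{\R}{\mathbb R}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Ranp}{\R_{\mathrm{an},p}}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Generic tameness and focal stability]{A generalization of Grigoriev's tameness theorem\\ and the focal stability conjecture}
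\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper has two parts, the second built on the first.

In the first part we study functions obtained from smooth data by continuous operations that preserve real analyticity, such as solving a differential equation. For Baire generic data, any countable collection of them generates, together with all restricted analytic functions, a polynomially bounded o-minimal structure. In particular the flow of a generic smooth vector field on a compact manifold is tame on bounded time intervals. The earlier theorems of Grigoriev and Le Gal concern the generic function itself.

In the second part we prove that each first order property of a generic datum is shared by all nearby data, generic or not, and that compact definable sets are topologically stable. This settles the focal stability conjecture of Kupka, Peixoto and Pugh for smooth metrics on compact manifolds, in every dimension and with conjugate points allowed: the focal decomposition of a generic metric is stable up to any prescribed length. An example shows that the length has to be bounded.
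\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Tame geometry grew out of the study of real analytic sets. Gabrielov proved in \cite{Gab} that the complement of a subanalytic set is subanalytic, and van den Dries deduced in \cite{vdD1} that the expansion $\Ran$ of the real field by the restricted analytic functions is o-minimal. Analytic differential equations have analytic solutions, so this theory controls everything an analytic flow does in bounded time. In this way Buchner \cite{Buc1} triangulated the cut locus of an analytic metric, and Kupka and Peixoto \cite{KP}, following Peixoto and Thom \cite{PT}, stratified its focal decomposition. The latter is defined as follows. Let $g$ be a Riemannian metric on a compact manifold $M$ of dimension $m$. The index of a vector $v\in T_xM$ is
\[I_g(v):=\#\{w\in T_xM\ |\ |w|_g=|v|_g,\ \exp_xw=\exp_xv\}\in\{1,2,\ldots,\infty\}\]
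and the \emph{focal decomposition} is the partition of $TM$ into the sets
\[\Sigma_i(g):=\{v\in TM\ |\ I_g(v)=i\}.\]

For smooth data no such theory can hold without exceptions: Gluck and Singer \cite{GS} found smooth metrics whose cut loci cannot be triangulated. One may still hope that the exceptions are meagre. Grigoriev \cite{Gri}, motivated by generic control systems, proved that a generic smooth function restricted to a cube generates an o-minimal structure, and Le Gal \cite{LeG} gave a different approach to this result. Both work with multijets, that is, with finitely many derivatives at finitely many points. This does not reach the flow of a vector field, which depends on the field along a whole arc.

Objects built from flows have therefore been treated one at a time. Buchner \cite{Buc2} (for $m\leq6$) and Wall \cite{Wall} proved the generic stability of the cut locus of a point. Kupka, Peixoto and Pugh \cite{KPP} proved that $I_g\leq2m+2$ for a generic metric and conjectured that the focal decomposition of a generic metric is stable under perturbations. Peixoto and Pugh \cite{PP} proved this \emph{focal stability conjecture} for surfaces without conjugate points. We know of no other case in which it has been established.

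Our aim is one theorem that gives tameness and stability for all objects of this kind. The proof uses no transversality. It needs only that analytic data are dense, so it also applies under constraints such as a symmetry or a fixed conformal class.

The setting is a Baire space $P$ of ``data'' with a dense subset $A$ of ``analytic data''. An \emph{operation} is a real function $F(p,x)$ on an open subset of $P\times\R^n$ which is continuous together with all its derivatives in $x$ and is analytic in $x$ whenever $p\in A$. The coordinates of the flow of a vector field $p$ are the basic example. Given a countable set $\mcF$ of operations, let $\R_p$ be the expansion of the ordered real field by the restrictions of the functions $F(p,-)$, $F\in\mcF$, to compact rational boxes in their domains. Let $\Ranp$ be the corresponding expansion of $\Ran$. The structures $\R_p$ have a common language, and by a formula we mean one in this language without parameters. The main result (Theorem \ref{main} below) is the following.

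\begin{stheorem}
For every $p$ in a residual subset of $P$:
\begin{itemize}
\item[(i)] $\Ranp$ is o-minimal and polynomially bounded;
\item[(ii)] each sentence true in $\R_p$ is true in $\R_{p'}$ for all $p'$ in a neighbourhood of $p$;
\item[(iii)] if formulas define in $\R_p$ a compact set and finitely many subsets of it, then the sets they define in $\R_{p'}$ form a topologically trivial family over a neighbourhood of $p$.
\end{itemize}
\end{stheorem}

In (ii) and (iii) the structure $\R_{p'}$ need not be o-minimal. Applying the theorem to the exponential map gives the next statement (Theorem \ref{focal}), where $D_\ell(g)=\{v\in TM\ |\ |v|_g\leq\ell\}$.

\begin{stheorem}
Let $M$ be a compact manifold, $x\in M$ and $\ell>0$. For $g$ in an open dense set of smooth metrics and all $g'$ near $g$ there are homeomorphisms $h_{g'}:D_\ell(g)\to D_\ell(g')$ which preserve the index and the tangent space at $x$. They depend continuously on $g'$, and $h_g=\id$.
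\end{stheorem}

Thus a generic metric is focally stable on every bounded part of $TM$ and of $T_xM$. The size of the allowed perturbation depends on $\ell$. This cannot be avoided, since for $\ell=\infty$ no negatively curved metric is stable (Example \ref{unbounded}). All our metrics are $C^\infty$; we do not treat finitely differentiable ones.

The paper is arranged as follows. Section \ref{s_op} enlarges $\mcF$ to a countable set closed under the usual constructions of local analysis. Section \ref{s_qa} shows that the resulting germs are quasianalytic for generic $p$. The category argument there is the one behind Fort's theorem \cite{Fort} on semicontinuous set-valued maps. As in \cite{LeG}, o-minimality then follows from the theorem of Rolin, Speissegger and Wilkie \cite{RSW}.

Section \ref{s_fam} studies compact sets that depend continuously on $p$. Its use of closures and of induction on dimension is modelled on the proofs of the theorems of the complement in \cite{Gab2} and \cite{Wil}. In Section \ref{s_triv} we construct the trivialization, and Section \ref{s_main} contains the main theorem and its applications. The results on o-minimal structures that we quote are stated in Appendix \ref{app}.

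\section{Operations on smooth data}\label{s_op}

In this section we attach to each datum $p$ a system of algebras of smooth germs. These algebras must contain all real constants and all analytic germs, while a category argument can deal with only countably many conditions. We reconcile the two demands by letting operations depend on a parameter in a compact space.

Throughout, $P$ is a Baire space and $A\subseteq P$ a dense subset. A box is a product of compact intervals of positive length. Manifolds have no boundary.

\begin{definition}
Let $Q$ be a compact metrizable space and $n\geq1$. An \emph{operation with parameters in $Q$} is a function $F:\Omega\to\R$ on an open subset $\Omega\subseteq P\times Q\times\R^n$ such that
\begin{itemize}
\item[(a)] $F$ and all its partial derivatives in $x\in\R^n$ exist and are continuous on $\Omega$;
\item[(b)] $F(a,q,-)$ is real analytic on its domain for all $a\in A$ and $q\in Q$.
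\end{itemize}
When $Q$ is a point we omit it and speak of an \emph{operation}.
\end{definition}

\begin{example}\label{flows}
By a theorem of Whitney we may regard a compact manifold $M$ as an analytic submanifold of $\R^N$. Let $\rho:U\to M$ be the analytic retraction of a tubular neighbourhood. Let $P$ be the Fr\'echet space of smooth vector fields on $M$ and $A$ the set of analytic ones. It is dense, as one sees by approximating a field by a polynomial map and projecting to $TM$. If $\Phi^X$ is the flow of $X$, then the coordinates of
\[(X,t,y)\mapsto\Phi^X_t(\rho(y))\]
are operations on $P\times\R\times U$. Here (a) is the continuous dependence of solutions of the equation and of its variational equations on the coefficients, and (b) is Cauchy's theorem.

In the same way analytic metrics are dense in the Baire space of smooth metrics. The coordinates of
\begin{equation}\label{exp}
(g,y,v)\mapsto\exp^g_{\rho(y)}(d\rho_yv)\qquad\text{and}\qquad(g,y,v)\mapsto|d\rho_yv|_g^2
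\end{equation}
are operations in the variables $(y,v)\in U\times\R^N$. On $TM\subseteq U\times\R^N$ they restrict to the exponential map and the squared norm.
\end{example}

\begin{construction}\label{constr}
From operations with parameters we form new ones in four ways.
\begin{itemize}
\item[(1)] The composition $F(p,q_0,G_1(p,q_1,x),\ldots,G_n(p,q_n,x))$ on its natural domain. Its parameter space is $Q_0\times\cdots\times Q_n$.
\item[(2)] The partial derivative $\partial_iF$.
\item[(3)] The divided difference
\[\delta_iF(p,q,x)=\int_0^1\partial_iF(p,q,x_1,\ldots,tx_i,\ldots,x_n)\,dt,\]
defined where the whole segment of integration lies in $\Omega$.
\item[(4)] For $n\geq2$ and rational $b<c$, the implicit function. It is defined at $(p,q,x')$ if $\{(p,q,x')\}\times[b,c]\subseteq\Omega$, if $\partial_nF>0$ on this segment, and if $F(p,q,x',b)<0<F(p,q,x',c)$. Its value is the zero of $F(p,q,x',-)$ in $(b,c)$.
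\end{itemize}
\end{construction}

\begin{lemma}
Each of these constructions yields an operation with parameters.
\end{lemma}

\begin{proof}
The domains are open; in (3) and (4) this follows from the compactness of the segments. Condition (a) is clear in (2). It follows from the chain rule in (1) and from differentiation under the integral in (3). In (4) the zero is continuous by strict monotonicity, and its derivatives are polynomials in the derivatives of $F$ and in $1/\partial_nF$, evaluated at the zero. All four constructions preserve analyticity in $x$, which gives (b).
\end{proof}

\begin{notation}
Fix a countable set $\mcF$ of operations. For $n\geq1$ consider the universal power series
\[U_n(p,q,x)=\sum_{\alpha\in\mathbb N^n}q_\alpha x^\alpha,\qquad q\in[-1,1]^{\mathbb N^n},\quad x\in(-1,1)^n.\]
It is an operation with parameters in a Hilbert cube. Let $\mcG$ be the smallest set which contains $\mcF$, the $U_n$ and the polynomials with rational coefficients, and is closed under Construction \ref{constr}. It is countable. For $p\in P$ let $\mcC_n(p)$ be the set of germs at $0\in\R^n$ of the functions $G(p,q,-)$, where $G\in\mcG$ and $(p,q,0)$ lies in the domain of $G$.
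\end{notation}

\begin{lemma}\label{germs}
The sets $\mcC_n(p)$ are $\R$-algebras containing the analytic germs. They are closed under composition, partial derivatives, the operators $\delta_i$ and implicit functions. If $(p,q,y)$ lies in the domain of $G\in\mcG$, then the germ of $x\mapsto G(p,q,y+x)$ belongs to $\mcC_n(p)$.
\end{lemma}

\begin{proof}
For an analytic germ $h=\sum h_\alpha x^\alpha$ there is a positive integer $k$ with $|h_\alpha|\leq k^{1+|\alpha|}$. Hence $h(x)=k\,U_n(p,q,kx)$ for some $q$.

By (1), the germ of $G(p,q,f_1,\ldots,f_n)$ lies in $\mcC_l(p)$ whenever $f_j\in\mcC_l(p)$ and $(p,q,f(0))$ is in the domain of $G$. This gives sums, products and compositions. With the analytic germs $f_j=y_j+x_j$ it gives the last assertion.

The remaining claims follow from (2), (3) and (4). For the implicit function of a germ $f$ with $f(0)=0\neq\partial_nf(0)$, apply (4) to $f$ or $-f$ with small $b<0<c$.
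\end{proof}

\section{A quasianalyticity theorem}\label{s_qa}

Here we prove part (i) of the main theorem. A function is flat at a point if its Taylor series there is zero. Flatness is a closed condition, and a closed condition satisfied by a generic datum is satisfied by all nearby data. Some of these are analytic, and for them a flat function vanishes identically. Vanishing then passes back to the generic datum in the limit.

\begin{proposition}\label{qa}
There is a residual set $\mcR_0\subseteq P$ such that for $p\in\mcR_0$ and every $n$, the only germ in $\mcC_n(p)$ that is flat at $0$ is the zero germ.
\end{proposition}

\begin{proof}
Let $G\in\mcG$ have domain $\Omega\subseteq P\times Q\times\R^n$. Fix a countable collection of compact subsets of $Q$ that contains a neighbourhood basis of each point. For $K$ in this collection and $B=[-1/k,1/k]^n$ put
\begin{align*}
V&=\{p\in P\ |\ \{p\}\times K\times B\subseteq\Omega\},\\
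Z(G,K,B)&=\{p\in V\ |\ G(p,q,-)\text{ is flat at $0$ for some }q\in K\}.
\end{align*}
The set $V$ is open. The set $Z=Z(G,K,B)$ is closed in $V$, being the projection of a closed subset of $V\times K$ along a compact factor. So $Z\setminus\interior Z$ is nowhere dense. Let $\mcR_0$ be the complement of the union of these countably many sets.

Let $p\in\mcR_0$ and suppose that $G(p,q,-)$ is flat at $0$. Choose $B$ with $\{(p,q)\}\times B\subseteq\Omega$. Let $x\in B$ and $\varepsilon>0$. There are an open set $W\ni p$ and a member $K\ni q$ of the collection such that $W\times K\times B\subseteq\Omega$ and
\[|G(p',q',x)-G(p,q,x)|<\varepsilon\qquad\text{for all }(p',q')\in W\times K.\]
The point $p$ lies in $Z(G,K,B)$ and hence in its interior. As $A$ is dense, there is some $a\in A\cap W\cap Z(G,K,B)$. Thus $G(a,q',-)$ is flat at $0$ for some $q'\in K$. This function is analytic near the connected set $B$, so it vanishes on $B$. Therefore $|G(p,q,x)|<\varepsilon$. Since $x$ and $\varepsilon$ were arbitrary, $G(p,q,-)$ vanishes on $B$.
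\end{proof}

\begin{notation}
We add to the language of ordered rings a function symbol $F_B$ for each $F\in\mcF$ and each box $B$ of the right dimension with rational vertices. If $\{p\}\times B$ lies in the domain of $F$, we interpret $F_B$ as $F(p,-)$ on $B$ and as $0$ outside $B$. Otherwise we interpret it as $0$ everywhere. This defines the structure $\R_p$, and adding all restricted analytic functions gives $\Ranp$. \emph{Formulas} and \emph{sentences} are those of the countable language of $\R_p$, without parameters. \emph{Definable} means definable with real parameters.
\end{notation}

\begin{theorem}\label{tame}
For $p\in\mcR_0$ the structures $\Ranp$ and $\R_p$ are o-minimal and polynomially bounded.
\end{theorem}

\begin{proof}
For a box $B\subseteq\R^n$ let $\mcC_B$ consist of the restrictions to $B$ of those smooth functions $f$, defined near $B$, for which the germ of $x\mapsto f(y+x)$ lies in $\mcC_n(p)$ at every point $y$ of their domain. We check the hypotheses of Theorem \ref{rsw}.

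By Lemma \ref{germs} the associated algebras of germs are the $\mcC_n(p)$, and (C1)--(C4) and (C6) hold. Condition (C5) is Proposition \ref{qa}. For (C7), suppose that the Taylor series of $f\in\mcC_n(p)$ is divisible by $x_i$. The germ $f(x_1,\ldots,0,\ldots,x_n)$, with $0$ in the $i$-th place, lies in $\mcC_n(p)$ and is flat. So it is zero, and $f=x_i\,\delta_if$.

Hence $\R_\mcC$ is o-minimal and polynomially bounded. By Lemma \ref{germs} it defines the restricted analytic functions and the functions $F_B$. So every set definable in $\Ranp$ or $\R_p$ is definable in $\R_\mcC$.
\end{proof}

\section{Families of compact sets}\label{s_fam}

Theorem \ref{tame} says nothing about data outside $\mcR_0$, whereas stability concerns all small perturbations. The bridge is polynomial boundedness. It provides inequalities of \L ojasiewicz type, and with a fixed exponent and constant each of them is a closed condition on $p$. Only countably many exponents and constants are needed, so the inequalities hold uniformly on open sets of data.

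Let $I=[-1,1]$. We give the set of compact subsets of $I^n$ the topology of the Hausdorff distance $d_H$, with the empty set as an isolated point.

\begin{definition}
A \emph{family} in $I^n$, $n\geq0$, is an assignment $p\mapsto X_p\subseteq I^n$ such that $X_p$ is definable in $\R_p$ for all $p\in\mcR_0$. It is \emph{regular} if, on some open dense subset of $P$, the set $X_p$ is compact and depends continuously on $p$. It is \emph{constructible} if it agrees on some open dense subset of $P$ with a finite Boolean combination of regular families.
\end{definition}

Operations on families are performed for each $p$ separately. Finite unions, products and coordinate projections of regular families are clearly regular.

\begin{lemma}\label{baire}
Let $W\subseteq P$ be open, and let countably many closed subsets $E_j$ of $W$ cover $W\cap\mcR_0$. Then the union of their interiors is dense in $W$.
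\end{lemma}

\begin{proof}
An open subset of $W$ that misses all the interiors is covered by $P\setminus\mcR_0$ and the nowhere dense sets $E_j\setminus\interior E_j$. So it is meagre, and therefore empty.
\end{proof}

\begin{lemma}\label{cap}
If $X$ and $Y$ are regular families in $I^n$, then so is $X\cap Y$.
\end{lemma}

\begin{proof}
Take an open dense set on which both families are compact and continuous. The part of it where $X_p$ or $Y_p$ is empty is open and closed in it, and there the intersection is constant. Let $W$ be the remaining part. The function
\[u_p(x)=\dist(x,X_p)+\dist(x,Y_p)\]
is continuous on $W\times I^n$. For positive integers $k$ and $c$ set
\begin{align*}
E_k&=\{p\in W\ |\ u_p\geq1/k\text{ on }I^n\},\\
E_{k,c}&=\{p\in W\ |\ \forall x\in I^n\ \exists z\in I^n:\ u_p(z)=0,\ |x-z|^k\leq c\,u_p(x)\}.
\end{align*}
These sets are closed in $W$. For $E_{k,c}$ this is because, for each fixed $x$, the condition describes the projection of a closed subset of $W\times I^n$.

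They also cover $W\cap\mcR_0$. If $X_p\cap Y_p$ is empty, then $p$ lies in some $E_k$. If it is not, apply the \L ojasiewicz inequality (Theorem \ref{facts}(f)) to $u_p$ and $\dist(-,X_p\cap Y_p)$.

On $E_k$ the intersection is constantly empty. For $p,p'\in E_{k,c}$ and $x\in X_p\cap Y_p$ we have
\[\dist(x,X_{p'}\cap Y_{p'})^k\leq c\,u_{p'}(x)\leq c\bigl(d_H(X_p,X_{p'})+d_H(Y_p,Y_{p'})\bigr),\]
and the same holds with $p$ and $p'$ exchanged. So $X\cap Y$ is continuous on $E_{k,c}$, and Lemma \ref{baire} finishes the proof.
\end{proof}

\begin{lemma}\label{closure}
If $X$ and $Y$ are regular families in $I^n$, then so is $Z=\overline{X\setminus Y}$.
\end{lemma}

\begin{proof}
Again take an open dense set on which both families are compact and continuous. Where $X_p$ or $Y_p$ is empty we have $Z_p=X_p$. Let $W$ be the remaining part. Let $E_k$ be the set of $p\in W$ such that for every $x\in X_p\setminus Y_p$ and every $\varepsilon\in(0,1/k]$
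\begin{equation}\label{deep}
\exists z\in X_p:\quad|z-x|\leq\varepsilon,\quad\dist(z,Y_p)\geq\varepsilon^k.
\end{equation}

First we show that $E_k$ is closed in $W$. For fixed $\varepsilon$, the pairs $(p,x)\in W\times I^n$ satisfying \eqref{deep} form a closed set, as $z$ ranges over the compact set $I^n$. Suppose that \eqref{deep} fails at $(p,x)$, where $x\in X_p\setminus Y_p$. For $p'$ near $p$ choose $x'\in X_{p'}$ with $|x-x'|\leq d_H(X_p,X_{p'})$. Then $x'\notin Y_{p'}$ and \eqref{deep} fails at $(p',x')$. So the complement of $E_k$ is open.

Next we show that the $E_k$ cover $W\cap\mcR_0$. If $X_p\subseteq Y_p$, then $p$ lies in all of them. Otherwise consider the definable function
\[\mu(\varepsilon)=\inf_{x\in X_p\setminus Y_p}\max\{\dist(z,Y_p)\ |\ z\in X_p,\ |z-x|\leq\varepsilon\}.\]
It is positive for $\varepsilon>0$, because the bounded set $X_p\setminus Y_p$ contains a finite $\varepsilon$-net of itself. By polynomial boundedness, for large $k$ we have $\mu(\varepsilon)\geq\varepsilon^k$ on $(0,1/k]$. This means $p\in E_k$.

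Finally let $p,p'\in E_k$ and $0<\varepsilon\leq1/k$. Suppose that $d_H(X_p,X_{p'})$ and $d_H(Y_p,Y_{p'})$ are at most $\eta<\varepsilon^k/2$. Given $x\in X_p\setminus Y_p$, take $z$ as in \eqref{deep} and $z'\in X_{p'}$ with $|z-z'|\leq\eta$. Then
\[\dist(z',Y_{p'})\geq\varepsilon^k-2\eta>0,\qquad|z'-x|\leq2\varepsilon.\]
By symmetry, either $Z_p$ and $Z_{p'}$ are both empty or $d_H(Z_p,Z_{p'})\leq2\varepsilon$. So $Z$ is continuous on $E_k$, and Lemma \ref{baire} applies.
\end{proof}

By Lemma \ref{cap}, a constructible family agrees on an open dense set with a finite union of differences of regular families. Together with Lemma \ref{closure} this gives:

\begin{corollary}\label{closure2}
The closure of a constructible family is regular. \qed
\end{corollary}

\begin{proposition}\label{proj}
The image of a constructible family in $I^{n+1}$ under the projection $\pi:I^{n+1}\to I^n$ is constructible.
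\end{proposition}

\begin{proof}
It is enough to treat $Y=\pi(X\setminus X')$ with $X$ and $X'$ regular. We work on an open dense set $W$ on which both are compact and continuous. Put $u_p(w)=\min(1,\dist(w,X'_p))$, with $u_p=1$ if $X'_p$ is empty. Define the families
\begin{align*}
C_p&=\overline{Y_p}=\pi\bigl(\,\overline{X_p\setminus X'_p}\,\bigr),\\
H_p&=\{(\pi(w),s\,u_p(w))\ |\ w\in X_p,\ 0\leq s\leq1\},\\
D_p&=\bigl\{x\in I^n\ \big|\ (x,0)\in\overline{(C_p\times[0,1])\setminus H_p}\,\bigr\}\subseteq C_p.
\end{align*}
The family $H$ is regular because $u$ is continuous on $W\times I^{n+1}$. The families $C$ and $D$ are regular by Lemmas \ref{cap} and \ref{closure}.

For $p\in W$, a point $x$ lies in $Y_p$ exactly when $(x,t)\in H_p$ for some $t>0$. If $x\in C_p\setminus D_p$, then $(x,t)\in H_p$ for all small $t>0$. Hence on all of $W$
\begin{equation}\label{step}
Y=(C\setminus D)\cup Y^1,\qquad Y^1:=Y\cap D=\pi\bigl((X\cap(D\times I))\setminus X'\bigr).
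\end{equation}
The first term is constructible, and $Y^1$ has the same form as $Y$.

We claim that $\dim D_p<\dim Y_p$ whenever $p\in W\cap\mcR_0$ and $Y_p\neq\emptyset$. The function
\[\nu(x)=\max\{t\ |\ (x,t)\in H_p\}\]
is definable on $C_p$ and positive on $Y_p$, and the fibre of $H_p$ over $x\in C_p$ is $[0,\nu(x)]$. Partition $C_p$ into finitely many definable sets $S_j$ on each of which $\nu$ is continuous. Suppose that $x\in Y_p$ lies in none of the frontiers $\overline{S_j}\setminus S_j$. Then $\nu:C_p\to\R$ is continuous and positive at $x$. So $H_p$ contains a neighbourhood of $(x,0)$ in $C_p\times[0,1]$, and $x\notin D_p$. Therefore
\[D_p\subseteq(\overline{Y_p}\setminus Y_p)\cup\bigcup_j(\overline{S_j}\setminus S_j),\]
and the claim follows from Theorem \ref{facts}(a).

Now apply \eqref{step} $n+1$ times. On an open dense set, $Y$ becomes the union of a constructible family and a family $Y^{n+1}$ of the same form as $Y$. By the claim, $Y^{n+1}_p$ is empty for all $p$ in a residual set. The closure of $Y^{n+1}$ is regular and the empty set is an isolated point, so $Y^{n+1}_p$ is empty on an open dense set.
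\end{proof}

\section{Constructing the trivialization}\label{s_triv}

We now pass from families of compact sets to arbitrary formulas. Once we know that sentences persist, the trivialization comes from the triangulation theorem, since ``this formula defines a triangulation'' is a sentence.

To deal with unbounded sets we use the semialgebraic homeomorphism $\tau(t)=t/(1+|t|)$ from $\R$ onto $(-1,1)$, applied to each coordinate. For a formula $\varphi(x_1,\ldots,x_n)$ let $\varphi_p\subseteq\R^n$ be the set it defines in $\R_p$.

\begin{proposition}\label{formulas}
For every formula $\varphi$ the family $p\mapsto\tau(\varphi_p)$ is constructible.
\end{proposition}

\begin{proof}
A semialgebraic subset of $I^n$ is a Boolean combination of compact semialgebraic sets, so it is constructible as a constant family.

Consider a symbol $F_B$, and let $V$ be the open set of those $p$ for which $\{p\}\times B$ lies in the domain of $F$. The graph of $F_B$ over $B$ is compact and continuous in $p$ on the open dense set $V\cup\interior(P\setminus V)$. The rest of the graph is semialgebraic and independent of $p$. So the proposition holds for the formula $y=F_B(x)$.

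By introducing auxiliary variables, every formula is built from these formulas and from polynomial equations and inequalities, using connectives and existential quantifiers. On the side of sets this amounts to products with $(-1,1)$, permutations of coordinates, Boolean operations inside $(-1,1)^n$, and projections. All of them preserve constructibility, the last by Proposition \ref{proj}.
\end{proof}

\begin{notation}
By Corollary \ref{closure2}, for each formula $\varphi$ there is an open dense set $W_\varphi\subseteq P$ on which the closure of $\tau(\varphi_p)$ is continuous. We put
\[\mcR=\mcR_0\cap\bigcap_\varphi W_\varphi.\]
There are countably many formulas, so $\mcR$ is residual.
\end{notation}

\begin{corollary}\label{sentences}
The truth value of a sentence $\varphi$ in $\R_p$ is locally constant on $W_\varphi$.
\end{corollary}

\begin{proof}
This is the case $n=0$. The one-point space $I^0$ has two compact subsets, and both are isolated.
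\end{proof}

\begin{proposition}\label{triv}
Let $p\in\mcR$. Let $\kappa,\varphi^1,\ldots,\varphi^s$ be formulas such that $\kappa_p\subseteq\R^n$ is compact and contains every $\varphi^i_p$. Then there are an open neighbourhood $W$ of $p$, a finite simplicial complex $\Delta$, unions $S^i$ of its open simplices and a continuous map
\[\theta:W\times|\Delta|\to\R^n\]
such that, for all $p'\in W$, the map $\theta_{p'}=\theta(p',-)$ is a homeomorphism onto $\kappa_{p'}$ with $\theta_{p'}(S^i)=\varphi^i_{p'}$.
\end{proposition}

\begin{proof}
By Theorem \ref{facts}(d) there is a homeomorphism $|\Delta|\to\kappa_p$, definable in $\R_p$, which takes certain unions $S^i$ of open simplices to the $\varphi^i_p$. We realize $\Delta$ as a subcomplex of a standard simplex, so that $|\Delta|$ and the $S^i$ are given by formulas of ordered rings.

The graph of the homeomorphism is given by $\psi(y,x,c)$ for some formula $\psi$ and some tuple $c$ of real numbers. The set of all $c$ for which $\psi(-,-,c)$ defines a homeomorphism with the same properties is nonempty and is defined without parameters. By Theorem \ref{facts}(c) it contains a point defined without parameters. We may therefore assume that $c$ does not occur.

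Now one sentence says that $\psi$ defines the graph of a homeomorphism from $|\Delta|$ onto the set defined by $\kappa$, taking each $S^i$ onto the set defined by $\varphi^i$. It is true in $\R_p$. By Corollary \ref{sentences} it is true in $\R_{p'}$ for all $p'$ in an open neighbourhood $W\subseteq W_\psi$ of $p$. Let $\theta_{p'}$ be the homeomorphism with graph $\psi_{p'}$.

These graphs are compact, so $\tau(\psi_{p'})$ equals its closure and depends continuously on $p'\in W$. Hence $\tau\circ\theta:W\times|\Delta|\to I^n$ has a closed graph. Its target is compact, so it is continuous, and so is $\theta$.
\end{proof}

\section{The main theorem}\label{s_main}

In this last section we collect the results and apply them to flows and to focal decompositions. Theorem \ref{tame}, Corollary \ref{sentences} and Proposition \ref{triv} together give:

\begin{theorem}\label{main}
Let $P$ be a Baire space, $A\subseteq P$ a dense subset and $\mcF$ a countable set of operations. There is a residual set $\mcR\subseteq P$ such that for every $p\in\mcR$:
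\begin{itemize}
\item[(i)] $\Ranp$ is o-minimal and polynomially bounded;
\item[(ii)] each sentence true in $\R_p$ is true in $\R_{p'}$ for all $p'$ in a neighbourhood of $p$;
\item[(iii)] if $\kappa,\varphi^1,\ldots,\varphi^s$ are formulas, and $\kappa_p$ is compact and contains the $\varphi^i_p$, then over a neighbourhood of $p$ the tuples $(\kappa_{p'},\varphi^1_{p'},\ldots,\varphi^s_{p'})$ are triangulated by one finite complex, continuously in $p'$, as in Proposition \ref{triv}. \qed
\end{itemize}
\end{theorem}

From now on $M\subseteq\R^N$ is a compact analytic manifold. Example \ref{flows} immediately gives the following.

\begin{corollary}\label{flowcor}
Let $P$ be a Baire space with a continuous map $p\mapsto X_p$ to the smooth vector fields on $M$, and suppose that $X_p$ is analytic for a dense set of $p$. Then for generic $p$ the restrictions of the flow of $X_p$ to the sets $[-T,T]\times M$ are all definable in one polynomially bounded o-minimal expansion of $\Ran$. \qed
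\end{corollary}

This covers all vector fields, the Hamiltonian fields of an analytic symplectic form, and the fields invariant under an analytic action of a compact group. In the last case analytic fields are dense by averaging.

\begin{note}
When $P$ is the space of all vector fields and $\dim M\geq1$, the conclusion fails on a dense set. Indeed, add to an analytic field a small field whose zero set is a Cantor set. The flow defines the sum and $\Ran$ defines the analytic summand, so the Cantor set is definable. The bound on time is needed as well, since the return times of a periodic orbit form an infinite discrete set.
\end{note}

\begin{theorem}\label{focal}
Let $P$ be the space of smooth metrics on $M$, or any Baire subspace of it in which the analytic metrics are dense. Let $x\in M$ and $\ell>0$. Then every $g$ in an open dense subset of $P$ has a neighbourhood $W$ in $P$ and a continuous family of homeomorphisms $h_{g'}:D_\ell(g)\to D_\ell(g')$, $g'\in W$, with $h_g=\id$ and
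\begin{align*}
h_{g'}(\Sigma_i(g)\cap D_\ell(g))&=\Sigma_i(g')\cap D_\ell(g')\qquad(1\leq i\leq\infty),\\
h_{g'}(T_xM\cap D_\ell(g))&=T_xM\cap D_\ell(g').
\end{align*}
Moreover the sets $\Sigma_i(g)\cap D_\ell(g)$ are unions of open simplices of a finite triangulation of $D_\ell(g)$.
\end{theorem}

\begin{proof}
Let $\mcF$ consist of the operations \eqref{exp}, the coordinates of $\rho$ and $d\rho$, and the constant functions whose values are $\ell$ and the coordinates of $x$. Cover $M$ by finitely many rational boxes contained in $U$. Then $M$, $TM$ and $T_xM$ are given by formulas, the first two through the equations $\rho(y)=y$ and $d\rho_yv=v$.

Let $g\in\mcR$. There is an integer $R$ such that $D_\ell(g')\subseteq M\times[-R,R]^N$ for all $g'$ near $g$. For such $g'$, fixed formulas define $D_\ell(g')$ and the relation
\[w\in J_{g'}(v)\iff v,w\in D_\ell(g')\text{ have the same base point, norm and exponential}.\]
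For $v\in D_\ell(g')$ the index $I_{g'}(v)$ is the cardinality of $J_{g'}(v)$.

The structure $\R_g$ is o-minimal. By Theorem \ref{facts}(b) there is an $s$ for which the following sentence is true in it: every set $J(v)$ with more than $s$ elements has a non-isolated point. By Theorem \ref{main}(ii) the sentence remains true for all $g'$ near $g$. So on $D_\ell(g')$ the index takes only the values $1,\ldots,s$ and $\infty$. The corresponding sets are defined by the formulas ``$J(v)$ has exactly $i$ elements'' and ``$J(v)$ has more than $s$ elements''.

Apply Theorem \ref{main}(iii) to $D_\ell$, these $s+1$ subsets and $T_xM\cap D_\ell$. We get triangulations $\theta_{g'}$ over an open neighbourhood $W$ of $g$, which we take small enough for the preceding two paragraphs. For any $g_1\in W$ the maps $h_{g'}=\theta_{g'}\theta_{g_1}^{-1}$ have the required properties at $g_1$. The union of the sets $W$ over all $g\in\mcR$ is open and dense.
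\end{proof}

Letting $\ell$ run over the positive integers, we obtain a residual set of metrics that are focally stable on all bounded parts of $TM$ and $T_xM$. We close with three examples. The first shows that nothing more is true in general.

\begin{example}[no stability without a bound on the length]\label{unbounded}
Let $m\geq2$, let $g$ have negative curvature and let $s>2m+2$. Choose geometrically distinct closed geodesics $c_1,\ldots,c_s$. Choose smooth functions $f_i\geq0$ that are positive somewhere on $c_i$ and vanish on the other $c_j$, and put $g_t=(1+\sum t_if_i)g$.

For small $t$ the metric $g_t$ is negatively curved, and $c_i$ continues smoothly to a closed geodesic of length $L_i(t)$. By the first variation formula, $\partial L_i/\partial t_j(0)$ is positive for $j=i$ and zero otherwise. So for every small $\varepsilon$, the difference $L_i(t)-L_i(0)$ has the sign of $t_i$ on the faces $t_i=\pm\varepsilon$ of the cube $[-\varepsilon,\varepsilon]^s$.

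Let $\gamma_i\in\pi_1(M,x)$ be freely homotopic to $c_i$; here we take $M$ connected. The class $\gamma_i^n$ contains a unique $g_t$-geodesic loop at $x$. Its length $\lambda_{i,n}(t)$ is continuous in $t$ and equals $nL_i(t)+O(1)$, uniformly on the cube. For large $L$ and $n_i=\lfloor L/L_i(0)\rfloor$, the function
\[\lambda_{i,n_i}(t)-L=n_i(L_i(t)-L_i(0))+O(1)\]
therefore has the sign of $t_i$ on those two faces. By the Poincar\'e--Miranda theorem these $s$ functions have a common zero $t$ in the cube. For this metric $g_t$ there is a vector of index at least $s$ in $T_xM$.

On the other hand, a generic metric has index at most $2m+2$ everywhere \cite{KPP}. So every neighbourhood of $g$ contains two metrics whose focal decompositions of $T_xM$, and of $TM$, cannot be matched by an index preserving bijection.
\end{example}

\begin{example}[cut loci]
Let $M$ be connected and $P$ as in Theorem \ref{focal}. Near a given metric the diameter is bounded, so a formula defines
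\[d_g(x,y)=\min\{|v|_g\ |\ \exp_xv=y\}.\]
A formula also defines the set $C_g$ of pairs $(x,y)$ with $y$ in the cut locus of $x$. It says that some minimizing geodesic from $x$ to $y$ ceases to minimize beyond $y$. By Theorem \ref{main} and Theorem \ref{facts}(d),(e), for generic $g\in P$ the cut loci of all points are triangulable and have finitely many homeomorphism types, and the pair $(M\times M,C_g)$ is topologically stable in $P$. This holds for instance within the conformal class of an analytic metric, or among the metrics invariant under an analytic action of a compact group.
\end{example}

\begin{example}[sub-Riemannian spheres]
Let $M$ be connected, and let $P$ be the space of smooth sub-Riemannian structures of rank $k$, where $3\leq k<m$. They are the sections of an analytic bundle over $M$, so $P$ is a Baire space in which the analytic structures are dense. The Hamiltonian $H$ and its flow give operations as in Example \ref{flows}. A generic structure is bracket generating by jet transversality. By a theorem of Chitour, Jean and Tr\'elat \cite{CJT} it has no nonconstant singular minimizing curve. Fix such a structure $p\in\mcR$.

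For each $\varepsilon>0$, the initial covectors $\xi$ of the minimizing normal geodesics on $[0,1]$ with endpoints at Euclidean distance at least $\varepsilon$ are bounded. We recall the argument, which is that of \cite{Agr}. Suppose $|\xi_j|\to\infty$. The controls are bounded, so a subsequence converges weakly to the control of a nonconstant minimizer. The lifts divided by $|\xi_j|$ solve the linear adjoint equations, and a subsequence of them converges to a nonzero solution that annihilates the distribution. The limit minimizer is then singular, a contradiction.

Thus for $|x-y|\geq\varepsilon$ the distance from $x$ to $y$ is the minimum of $\sqrt{2H(\xi)}$ over the covectors $\xi$ in a fixed bounded set with $\exp_x\xi=y$. It follows that every sphere of a generic smooth structure is definable in $\R_p$, and in particular triangulable. For analytic structures the corresponding subanalyticity results are in \cite{Agr} and \cite{AG}.
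\end{example}

\appendix
\section{O-minimal structures}\label{app}

We state here the results on o-minimality used above; the general references are \cite{vdD2} and \cite{DM}. An expansion of the ordered real field is \emph{o-minimal} if every definable subset of $\R$ is a finite union of points and intervals. It is \emph{polynomially bounded} if every definable $f:\R\to\R$ satisfies $|f(t)|\leq t^k$ for some $k$ and all large $t$.

\begin{theorem}[{\cite[Theorems 5.2 and 5.4]{RSW}}]\label{rsw}
For each box $B$ let $\mcC_B$ be an $\R$-algebra of functions $B\to\R$. Let $\mcC_n$ be the algebra of germs at $0$ of the members of those $\mcC_B$ for which $0\in\interior B\subseteq\R^n$. Assume the following.
\begin{itemize}
\item[(C1)] $\mcC_B$ contains the coordinates, and its members are smooth on $\interior B$.
\item[(C2)] If $f\in\mcC_B$ and $h:B'\to B$ has components in $\mcC_{B'}$, then $f\circ h\in\mcC_{B'}$.
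\item[(C3)] Every $f\in\mcC_B$ restricts to a member of $\mcC_{B'}$ for each box $B'\subseteq B$, and extends to a member of $\mcC_{B''}$ for some box $B''$ with $B\subseteq\interior B''$.
\item[(C4)] $\mcC_B$ is closed under partial derivatives.
\item[(C5)] The Taylor map $\mcC_n\to\R[[x_1,\ldots,x_n]]$ is injective.
\item[(C6)] If $n>1$, $f\in\mcC_n$ and $f(0)=0\neq\partial_nf(0)$, then there is $h\in\mcC_{n-1}$ with $h(0)=0$ and $f(x',h(x'))=0$.
\item[(C7)] If the Taylor series of $f\in\mcC_n$ is divisible by $x_i$, then $f=x_ih$ with $h\in\mcC_n$.
\end{itemize}
Then the expansion $\R_\mcC$ of the real field by the members of the $\mcC_B$, extended by zero, is o-minimal and polynomially bounded.
\end{theorem}

\begin{theorem}\label{facts}
The following hold in every o-minimal expansion of the real field.
\begin{itemize}
\item[(a)] The domain of a definable function has a finite definable partition into sets on which the function is continuous. For a nonempty definable set $X$ we have $\dim(\overline X\setminus X)<\dim X=\dim\overline X$. The dimension of a finite union of definable sets is the largest of their dimensions.
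\item[(b)] The finite members of a definable family of sets have bounded cardinality. An infinite definable set has a non-isolated point.
\item[(c)] A nonempty set defined without parameters contains a point defined without parameters.
\item[(d)] A compact definable set is definably homeomorphic to a finite simplicial complex, in such a way that finitely many given definable subsets correspond to unions of open simplices.
\item[(e)] The members of a definable family of sets have finitely many homeomorphism types.
\item[(f)] Suppose that the structure is polynomially bounded. If $u$ and $v$ are continuous definable functions on a compact set and $u^{-1}(0)\subseteq v^{-1}(0)$, then $|v|^k\leq c\,|u|$ for some positive integers $k$ and $c$.
\end{itemize}
\end{theorem}

Parts (a)--(e) are proved in Chapters 3, 4, 6, 8 and 9 of \cite{vdD2}, and part (f) in \cite{DM}.

\end{document}
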